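\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem*{lem*}{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem*{rems*}{Remarks}
\newcommand{\bF}{\mathbb F}\newcommand{\bG}{\mathbb G}\newcommand{\bN}{\mathbb N}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\fo}{\mathfrak o}\newcommand{\fp}{\mathfrak p}
\newcommand{\La}{\Lambda}\newcommand{\Ga}{\Gamma}\newcommand{\vt}{\vartheta}
\newcommand{\ov}{\overline}\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\Spd}{Spd}
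\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Div}{Div}\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sht}{Sht}\DeclareMathOperator{\Sat}{Sat}\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\LLC}{LLC}\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\Iw}{Iw}
\DeclareMathOperator{\cInd}{c-Ind}\DeclareMathOperator{\tr}{tr}

\title{On close groups and the local Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a quasisplit group over a nonarchimedean local field that splits over a wild cyclic extension of degree $p$. When the ramification break is large compared to the level, we prove (under mild conditions on the root datum) that the Fargues--Scholze correspondence for $G$ is a functorial lift of the one for a split group of a different type. For example, ${}^3D_4$ is governed by $G_2$, and ${}^2E_6$ by $F_4$. This holds with $\ov\bF_\ell$-coefficients over all local fields. With $\ov\bQ_\ell$-coefficients it holds over function fields, and it holds on inertia and for supercuspidal parameters over $p$-adic fields. The proof degenerates $G$ to a pseudo-reductive group and takes nearby cycles of Satake sheaves along the degeneration.
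\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Close groups}
Deligne \cite{Del84} and Kazhdan \cite{Kaz86} showed that, at a fixed level, both sides of the local Langlands correspondence only see a truncation of the local field. Li-Huerta \cite{LH24} proved that the Fargues--Scholze correspondence \cite{FS21} respects this, with $\ov\bF_\ell$-coefficients, and on wild inertia with $\ov\bQ_\ell$-coefficients. In these results the field moves, while the splitting field of the group has bounded ramification.

For wildly ramified groups, the splitting field can also run off to infinity. Such groups lie outside the scope of explicit descriptions of Fargues--Scholze parameters like \cite{CF26}. We show that their limit is a \emph{split} group with a different root system, and that the Langlands correspondence is continuous at this limit.

Fix a finite field $\bF_q$ of characteristic $p$ and a prime $\ell\neq p$, and put $F=\bF_q(\!(t)\!)$. Let $M\supseteq B\supseteq T$ be a pinned split connected reductive group over $\bZ$. Let $\theta$ be a pinned automorphism of order $p$ such that
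\begin{enumerate}
\item[a)] $\theta$ permutes a basis of $X_*(T)$,
\item[b)] no root is the sum of two roots in the same $\theta$-orbit.
\end{enumerate}
Condition a) holds when $M$ is simply connected or adjoint, and b) only excludes the outer automorphism of $A_{2r}$.

A \emph{wild extension} is a totally ramified cyclic extension $L/E$ of degree $p$ of local fields with residue field $\bF_q$, along with a generator $\sigma$ of $\Gal(L/E)$ and a uniformizer $\varpi$ of $L$. We allow either characteristic. Its \emph{break} is the integer $b$ such that $\sigma(\varpi)-\varpi$ has valuation $b+1$. A wild extension determines a quasisplit group $G$ over $E$ with
\[G(E)=M(L)^{\vt},\qquad\vt=\theta\sigma.\]
Let $H$ be the split group whose dual group is $\wh H=\wh G^\theta$. The main examples are:
\[
\begin{array}{c|ccccc}
p&2&2&2&3&\text{any}\\ \hline
G&\mathrm U_{2r}&\mathrm{Spin}^*_{2r+2}&{}^2E_6&{}^3D_4&\Res_{L/E}H\\
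H&\mathrm{SO}_{2r+1}&\mathrm{Sp}_{2r}&F_4&G_2&H
\end{array}
\]

We first compare parameters. Write $I^d$ for upper ramification subgroups. For $d\leq b$, we have isomorphisms
\[W_E/I_E^d\cong W_L/I_L^d\cong W_F/I_F^d.\]
The first comes from the inclusion $W_L\subseteq W_E$, and the second is Deligne's isomorphism for $\varpi\mapsto t$. Write $\kappa:W_E\to W_F/I^d_F$ for the resulting map. An $L$-parameter $\rho'$ for $H/F$ that is trivial on $I_F^d$ then has a \emph{lift}
\[\rho'^G:W_E\to\wh H\times\Gal(L/E)\subseteq\wh G\rtimes\Gal(L/E),\qquad w\mapsto(\rho'(\kappa w),w|_L).\]

Next, we compare representations. In characteristic $p$, there is an inseparable isogeny $\iota:H\to M^\theta$. Let $n$ be a positive multiple of $p$. Write $\mathsf K^n_L$ for the group of elements of $M(\cO_L)$ that are trivial mod $\varpi^n$ and lie in $B$ mod $\varpi^{n+1}$, and define $\mathsf K^n_F$ likewise. Put
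\[K^n=G(E)\cap\mathsf K^n_L,\qquad K'^n=\iota^{-1}(\mathsf K^n_F)\subseteq H(F).\]
The $K'^n$ form a neighborhood basis of $1$ in $H(F)$. For $b>n$, Howe's method \cite{How85,Gan15} gives an isomorphism of Hecke algebras over $\bZ$
\[\cH(G(E),K^n)\cong\cH(H(F),K'^n);\]
see Appendix \ref{s:hecke}. So over $\ov\bF_\ell$ or $\ov\bQ_\ell$, we get a bijection $\pi\leftrightarrow\pi'$ between smooth irreducible representations of $G(E)$ with $\pi^{K^n}\neq0$ and those of $H(F)$ with $\pi'^{K'^n}\neq0$. We say that these representations have \emph{level $n$}.

\subsection*{Local Langlands}
Write $\LLC_G$ and $\LLC_H$ for the semisimple correspondences of \cite{FS21}. We prove that $\pi'\mapsto\pi$ is Langlands functoriality for $\wh H\subseteq\wh G$.

\begin{thmA}
For every $n$, there exists an integer $d>n$ with the following property. For all wild extensions with break $b\geq d$ and all $\pi'$ of level $n$ over $\ov\bF_\ell$, the parameter $\LLC_H(\pi')$ is trivial on $I^d_F$, and
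\[\LLC_G(\pi)=\LLC_H(\pi')^G.\]
\end{thmA}

We deduce this from a congruence between excursion operators modulo any power of $\ell$, which is Theorem \ref{ss:excursion}. That congruence also gives a result in characteristic zero.

\begin{thmB}
For every $n$, there exists an integer $d>n$ with the following property. For all wild extensions with break $b\geq d$ and all $\pi'$ of level $n$ over $\ov\bQ_\ell$, the parameter $\rho'=\LLC_H(\pi')$ is trivial on $I^d_F$, and
\begin{enumerate}
\item[i)] $\LLC_G(\pi)$ and $\rho'^G$ agree on the inertia subgroup,
\item[ii)] if $\rho'$ has finite centralizer in $\wh H$, then $\LLC_G(\pi)=\rho'^G$,
\item[iii)] if $E$ has characteristic $p$, then $\LLC_G(\pi)=\rho'^G$.
\end{enumerate}
\end{thmB}

Thus the whole semisimple correspondence for $G_2$ in characteristic $3$, and for $F_4$ in characteristic $2$, is contained in the one for groups of type $D_4$ and $E_6$. This includes all wild supercuspidal representations, and the proof uses no description of them.

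\begin{rems*}\hfill
\begin{enumerate}
\item[1)] When $G=\Res_{L/E}H$ and $L$ is $p$-adic, Theorem A compares $H(L)$ with $H(F)$. This is the situation of \cite[Theorem A]{LH24}.
\item[2)] Several parts of the picture have precedents. Stulemeijer \cite{Stu16} showed that $\mathrm{SL}_2$ in characteristic $2$ is a Chabauty limit of unitary groups acting on a tree. Solleveld \cite{Sol23} related unipotent representations of ramified groups to those of a companion group. Our limit groups include the exotic pseudo-reductive groups of \cite[Chapter 7]{CGP15}, whose affine Grassmannians were studied by Louren\c co \cite{Lou19}.
\item[3)] The results have three limitations. The integer $d$ is not effective. We do not treat ${}^2A_{2r}$ or ${}^6D_4$. For $p$-adic $E$ and $\ov\bQ_\ell$-coefficients, we do not prove equality on the whole Weil group outside case ii).
\end{enumerate}
\end{rems*}

\subsection*{Idea of proof}
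Take a sequence of wild extensions $L_i/E_i$ whose breaks tend to infinity. Following \cite{LH24}, we assemble the $L_i$ into a family over $\bN\cup\{\infty\}$ with fiber $F$ at $\infty$. The $\sigma_i$ converge to the identity, so $L_i/E_i$ converges to the inseparable extension $F/F^p$. The groups $G_i$ fit into a smooth group scheme whose fiber at $\infty$ is not reductive. On the rings that occur for the Fargues--Fontaine curve, however, this fiber has the same points as $H$.

We therefore embed the affine Grassmannians and shtuka spaces of $G_i$ and $H$ into those of $M$, and we prove that the former converge to the latter. The key inputs are Ansch\"utz's extension theorem for parahoric torsors and a lemma on cocycles whose constants do not depend on the break.

In \cite{LH24}, all fibers have the same Satake category. Here they do not: the minuscule Schubert variety for $E_6$ degenerates to a singular one for $F_4$. We instead push Satake sheaves forward along $\bN\hookrightarrow\bN\cup\{\infty\}$. This is an analogue, over a profinite base, of the nearby cycles of Gaitsgory \cite{Gai01}, Zhu \cite{Zhu15}, and Richarz \cite{Ric16}. Hyperbolic localization shows that the limit is a Satake sheaf for $H$, so we get a homomorphism $\wh H\to\wh G$. Since $\sigma$ acts trivially on the limit space but through $\theta$ on cohomology, this homomorphism lands in $\wh G^\theta$.

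Excursion operators now spread out as in \cite{LH24}, which gives Theorem A. For Theorem B, we show that the relevant $\ell$-adically convergent sequences take finitely many values.

\subsection*{Outline}
In \S\ref{s:folding}, we construct the degenerating group scheme. In \S\ref{s:families}, we prove convergence of Grassmannians and shtuka spaces, and in \S\ref{s:satake}, we compute limits of Satake sheaves. We prove Theorems A and B in \S\ref{s:final}. Appendix \ref{s:hecke} treats Hecke algebras and depends only on \ref{ss:roots} and \ref{ss:iota}.

\subsection*{Notation}
Write $\Ga=\bZ/p$, identified with $\langle\theta\rangle$ and $\Gal(L/E)$. We write $\Rep$ for representations on finite free modules. All v-stacks are over $\ov\bF_q$, and all sheaf functors are derived. We fix $\sqrt q$, and we use the conventions of \cite{FS21} for the Satake equivalence and Hecke operators.

\section{Degenerating a quasisplit group}\label{s:folding}
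In this section, we twist $M$ by a cyclic cover that is allowed to ramify or to become inseparable. The twist remains smooth, and in the inseparable case it recovers $H$.

\subsection{}\label{ss:roots}
By condition b), distinct roots in a $\theta$-orbit are strongly orthogonal, and there is a Chevalley system $\{x_\alpha\}$ with $\theta\circ x_\alpha=x_{\theta\alpha}$ \cite[4.1.3]{BT84}. For each orbit $a$ of roots, put
\[n_a=\prod_{\alpha\in a}x_\alpha(1)x_{-\alpha}(-1)x_\alpha(1)\in M(\bZ)^\theta.\]
Every $\theta$-fixed element $w$ of the Weyl group is represented by a product $n_w$ of the $n_a$.

Call a scheme with a $\theta$-action \emph{standard} if it is a product of copies of $\bG_a$ and $\bG_m$ that $\theta$ permutes. By condition a), the big cell $\Omega\subseteq M$ and its translates $n_w\Omega$ are standard. Each of them is the nonvanishing locus of a $\theta$-invariant function. A $\theta$-fixed point of $M$ over a field lies in $BwB\subseteq n_w\Omega$ for some $\theta$-fixed $w$.

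\subsection{}\label{ss:iota}
The group $H$ has character lattice $X^*(T)^\theta$ and cocharacter lattice $X_*(T)_\theta$. Its roots are the sums $\sum_{\alpha\in a}\alpha$, and its coroots are the images of the $\alpha^\vee$. In particular, $M$ and $H$ have the same sum of positive roots $2\rho$.

Under a) and b), the group $M^\theta$ is split connected reductive, with maximal torus $T^\theta$ and root groups $u\mapsto\prod_{\alpha\in a}x_\alpha(u)$ \cite{ALRR22}. Consider the injection
\[\Nm=\textstyle\sum_{k\in\Ga}\theta^k:X_*(T)_\theta\to X_*(T)^\theta.\]
It sends the coroot of $H$ indexed by $a$ to $p/|a|$ times the coroot of $M^\theta$ indexed by $a$, and its transpose does the same for roots. So the isogeny theorem \cite[Theorem 6.1.16]{Con14} gives an isogeny $\iota:H\to M^\theta$ over $\bF_p$ inducing $\Nm$. We parametrize the root groups $y_a$ of $H$ so that
\[\iota(y_a(u))=\prod_{\alpha\in a}x_\alpha(u^{p/|a|}).\]
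The preimage of $n_w\Omega$ is a translate of the big cell of $H$. There, $\iota$ is the $p$-th power map on each fixed coordinate and the diagonal map on each free orbit of coordinates.

\subsection{}\label{ss:group}
Let $A'$ be a ring with an automorphism $\sigma$ of order $p$, and put $A=A'^\sigma$. Assume that $A'$ has an $A$-basis of size $p$ containing $1$. For an affine scheme $X$ of finite type over $\bZ$ with a $\theta$-action, and for an $A$-algebra $R$, put
\[X^\natural(R)=\{x\in X(R\otimes_AA')\mid\vt x=x\text{, and }f(x)\in R\text{ for all }f\in\cO(X)^\theta\}.\]
Because $\cO(X)^\theta$ is finitely generated, $X^\natural$ is a finitely presented closed subscheme of $\Res_{A'/A}X$. It is functorial in $X$. Write $\cG=M^\natural$.

\begin{prop*}
The scheme $\cG$ is a smooth closed subgroup of $\Res_{A'/A}M$. Over the open locus where $A'/A$ is a $\Ga$-torsor, it is the Galois twist of $M$.
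\end{prop*}
\begin{proof}
The last statement is Galois descent. For $f$ in $\cO(X)^\theta$, note that $X[1/f]^\natural$ is open in $X^\natural$.

Suppose that $X$ is standard. Then $\cO(X)^\theta$ is spanned by orbit sums of monomials. Let $x$ be a $\vt$-fixed point whose fixed coordinates lie in $R$. Each orbit sum evaluates at $x$ either to a trace $\sum_k\sigma^ku$, or to a product of fixed coordinates and norms $\prod_k\sigma^ku$ (and their inverses). These lie in $R$. Hence $X^\natural$ is a product with one factor $\bG_a$ or $\bG_m$ for each fixed coordinate, and one factor $\Res_{A'/A}\bG_a$ or $\Res_{A'/A}\bG_m$ for each free orbit. In particular, $X^\natural$ is smooth, and $(-)^\natural$ preserves products of standard schemes.

The group $\Ga$ acts transitively on each geometric fiber of $\Spec A'\to\Spec A$. So outside the torsor locus, such a fiber has one point. By \ref{ss:roots}, every point of $\cG$ outside the torsor locus therefore lies in some $(n_w\Omega)^\natural$. Thus $\cG$ is smooth. The same covering shows that $(M\times M)^\natural=\cG\times\cG$, so functoriality makes $\cG$ a subgroup.
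\end{proof}

\subsection{}\label{ss:limitfiber}
In the inseparable case, $\cG$ has the same points as $H$.

\begin{lem*}
Let $R$ be an $A$-algebra of characteristic $p$, and put $R'=R\otimes_AA'$. Assume that $R'$ is reduced, that $\sigma$ acts trivially on it, and that $R=(R')^p$. Then $\iota$ induces a bijection $H(R')\to\cG(R)$.
\end{lem*}
\begin{proof}
The map $\Spec R'\to\Spec R$ is a homeomorphism, and the hypotheses pass to localizations. So we can check this on $n_w\Omega$, where it follows from the descriptions in coordinates in \ref{ss:iota} and \ref{ss:group}.
\end{proof}

\subsection{}\label{ss:cocycle}
For a wild extension, $H^1(\Ga,\mathsf K^n_L)$ can be large. The next lemma shows that the cocycles we meet are nevertheless trivial, with no loss depending on the break.

\begin{lem*}
Let $L/E$ be a wild extension, and let $C/E$ be a complete valued field. Let $u\in M(\cO_C\otimes_{\cO_E}\cO_L)$ be trivial mod $\fp_E^n$, and assume that $c=u^{-1}\vt(u)$ lies in $M(L)$. Then $c=s^{-1}\vt(s)$ for some $s$ in $\mathsf K^n_L$.
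\end{lem*}
\begin{proof}
Form $\cG$ for $\cO_L/\cO_E$. Let $Z\subseteq\Res_{L/E}M$ be defined by $v^{-1}\vt(v)=c$, and let $\mathcal Z$ be its closure in $\Res_{\cO_L/\cO_E}M$. We have $Z_C=G_C\cdot u$. Closures commute with flat base change and $\cG$ is flat, so $\mathcal Z_{\cO_C}=\cG_{\cO_C}\cdot u$. By faithful flatness, $\mathcal Z$ is smooth over $\cO_E$, and $\mathcal Z(\cO_E/\fp_E^n)$ contains $1$. Hensel's lemma lifts this point to the desired $s$.
\end{proof}

\section{Shtuka spaces in families}\label{s:families}
In this section, we put a sequence of wild extensions into a family. We then show that the affine Grassmannians and shtuka spaces of the associated groups converge to those of $H$.

\subsection{}\label{ss:sequence}
Fix a sequence $(L_i/E_i,\sigma_i,\varpi_i)_{i\in\bN}$ of wild extensions, all of the same characteristic, with breaks $b_i\to\infty$. Write $G_i$ for the associated groups. We freely discard finitely many terms. In characteristic $0$, the absolute ramification index of $L_i$ is at least $(p-1)b_i$. So in either characteristic, $\varpi_i\mapsto t$ identifies $\cO_{L_i}/\varpi_i^{b_i}$ with $\bF_q[t]/t^{b_i}$.

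Put $\ov\bN=\bN\cup\{\infty\}$, $L_\infty=F$, $\varpi_\infty=t$, and $\sigma_\infty=1$. \textbf{In \S\ref{s:families} and \S\ref{s:satake}, the letters $L$ and $E$ denote the following rings.} Let $\cO_L$ be the ring of sequences $(a_i)_{i\in\ov\bN}$ with $a_i\in\cO_{L_i}$ such that, for each $m$, we have $a_i\equiv a_\infty$ mod $t^m$ for large $i$. Put $L=\cO_L[1/\varpi]$.

In characteristic $0$, this is the ring of \cite[2.4]{LH24}. That paper constructs Witt vectors, Fargues--Fontaine curves, $\Div^1$, affine Grassmannians, and $\Bun_M$ over it, and their fibers over $\ov\bN$ are the usual objects. In characteristic $p$, the family is constant. There, the objects and statements that we quote from \cite{LH24} are obtained from those of \cite{FS21} by taking the product with $\ov\bN$.

The $\sigma_i$ define an automorphism $\sigma$ of $\cO_L$. The norm of $\varpi_i$ is congruent to $\varpi_i^p$ mod $\varpi_i^{p+b_i}$. Hence $\cO_E=\cO_L^\sigma$ is the analogous ring for the fields $E_i$, with $E_\infty=\bF_q(\!(t^p)\!)$, and $1,\varpi,\dotsc,\varpi^{p-1}$ is an $\cO_E$-basis of $\cO_L$. Put $E=L^\sigma$. Proposition \ref{ss:group} gives a smooth affine group $\cG$ over $E$ whose fiber at $i\in\bN$ is $G_i$.

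\subsection{}\label{ss:weil}
Write $\Div$ for the space $\Div^1$ of $L$. It is proper and cohomologically smooth over $\ov\bN$ \cite[3.14, 4.14]{LH24}. Let $C$ be the perfectoid ring of \cite[2.13]{LH24}. It is a completed union of finite \'etale $L$-algebras, its fibers $C_i$ are completed algebraic closures of the $L_i$, and $\Spd C\cong\ov\bN\times\Spa C_\infty$.

Call a sequence $\gamma=(\gamma_i)_{i\in\ov\bN}$ with $\gamma_i\in W_{L_i}$ \emph{convergent} if, for each $d$, its images in $W_F/I^d_F$ converge to that of $\gamma_\infty$. Every element of $W_F$ occurs as some $\gamma_\infty$. Convergent sequences act on $\Spd C$ over $\Div$ \cite[3.16]{LH24}.

For $i$ in $\bN$, choose a lift $\wt\sigma_i\in I^{b_i}_{E_i}$ of $\sigma_i$. Put $\wt\sigma_\infty=1$.

\begin{lem*}
The $\wt\sigma_i$ define a continuous automorphism $\wt\sigma$ of $C$ extending $\sigma$.
\end{lem*}
\begin{proof}
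Let $a$ be an integral element of one of the finite \'etale algebras defining $C$. For large $i$, its component $a_i$ lies in the extension $L_i'/L_i$ that corresponds, under Deligne's isomorphism, to a fixed finite Galois extension of $F$ \cite[2.8]{LH24}. For large $i$, the field $L'_i$ is Galois over $E_i$. The image of $\wt\sigma_i$ in its Galois group lies in the upper, and hence the lower, ramification subgroup of index $b_i$. Since $[L'_i:L_i]$ is bounded, $\wt\sigma_i(a_i)-a_i$ tends to $0$. Now $C$ contains all null sequences, and the $\wt\sigma_i$ are isometries. The same applies to $\wt\sigma^{-1}$, so the result follows.
\end{proof}

\subsection{}\label{ss:gr}
Let $J$ be a finite set, and let $(x_j)_{j\in J}$ be a point of $\Div^J$ with values in an affinoid perfectoid space $S=\Spa(R,R^+)$. Here and below, products are taken over $\ov\bN$. Write $X_{S,E}$ and $X_{S,L}$ for the two Fargues--Fontaine curves.

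By the characterization of Witt vectors in \cite[3.3]{LH24}, we have $W_L(R^+)=W_E(R^+)\otimes_{\cO_E}\cO_L$. If $\xi\in W_L(R^+)$ cuts out an untilt as in \cite[3.13]{LH24}, then $\prod_k\sigma^k\xi\in W_E(R^+)$ cuts out the same untilt. Hence the image of $(x_j)$ in $X_{S,E}$ pulls back to the divisor $D=\sum_{j,k}\sigma^kx_j$ on $X_{S,L}$.

Write $\Gr^J\to\Div^J$ for the affine Grassmannian of $M$ along $D$. It is the pullback of $\Gr_M^{J\times\Ga}$ along $(x_j)\mapsto(\sigma^kx_j)$. By a \emph{bounded part} of $\Gr^J$, we mean a finite union of Schubert varieties. Bounded parts are proper over $\Div^J$. The positive loop group $L^+\cG$ acts on each of them through a jet group $L^m\cG$, which is cohomologically smooth over $\Div^J$ \cite[7.3, 7.7]{LH24}.

The group $\Ga^J$ acts on $\Gr^J$ by moving the $x_j$, which does not change $D$. This action is trivial on the fiber at $\infty$.

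For $i$ in $\bN$, let $\cP^J_i$ be the $\vt$-fixed locus in $\Gr^J_i$. It is the pullback to $\Div^J_i$ of $\Gr^J_{G_i}$. Over $\infty$, Lemma \ref{ss:limitfiber} applies to the rings $B^+_{\mathrm{dR}}$ and $B_{\mathrm{dR}}$, since $R$ is perfect. So $\iota$ identifies $L^+H$ and $LH$ with $L^+\cG_\infty$ and $L\cG_\infty$. The map $\iota:\Gr^J_H\to\Gr^J_\infty$ is injective and is proper over each bounded part, so it is a closed embedding. Let $\cP^J_\infty$ be its image.

\subsection{}\label{ss:closed}
Write $\cP^J$ for the union of the $\cP_i^J$ over all $i$ in $\ov\bN$.

\begin{prop*}
The subspace $\cP^J\subseteq\Gr^J$ is closed.
\end{prop*}
\begin{proof}
Let $S=\Spa(R,R^+)$ map to a bounded part of $\Gr^J$. We must show that the preimage of $\cP^J$ is closed. After localizing, we can lift the $x_j$ to untilts over $L$ so that no two of their images over $E$ differ by a nonzero power of Frobenius at any point. Let $\xi\in W_E(R^+)$ cut out the sum of these images.

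Let $\Sigma$ be the set of rank-$1$ points of $S$ that map to $\cP^J_i$ for some finite $i$. Since $\cP^J$ is closed in each fiber, it suffices to show that the closure of $\Sigma$ maps to $\cP^J$.

For $s$ in $\Sigma$, let $C_s$ be a completed algebraic closure of its residue field. By Beauville--Laszlo gluing, the point of $\Gr^J_{G_i}(C_s)$ defines a torsor on the punctured spectrum of $W_{E_i}(\cO_{C_s})$ that is trivialized away from $\xi$. We take this torsor to be under the parahoric model of $G_i$ attached to the pinning, which maps to $\Res_{\cO_{L_i}/\cO_{E_i}}M$. Ansch\"utz \cite{Ans22} proved, in either characteristic, that parahoric torsors on this punctured spectrum extend over the closed point, so they are trivial. Hence our point is represented by a $\vt$-fixed element
\[g_s\in M(W_{L_i}(\cO_{C_s})[1/\xi]).\]

Choose a closed embedding $M\subseteq\mathrm{SL}_N$. By boundedness, there is an $m$ independent of $s$ such that $\xi^mg_s$ has entries in $W_{L_i}(\cO_{C_s})$. Put $\wt R^+=\prod_s\cO_{C_s}$, topologized by a pseudouniformizer of $R$, and let $\wt S\to S$ be the associated affinoid perfectoid space. Witt vectors commute with products, so the $g_s$ define an element
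\[g\in\cG\big(W_E(\wt R^+)[1/\xi]\otimes_{\cO_E}E\big).\]

The map $\wt S\to\Gr^J$ given by $g$ and the composition $\wt S\to S\to\Gr^J$ agree at each $s$. Their equalizer is closed and stable under generalization, so it equals $\wt S$. By \ref{ss:gr}, the image of $\wt S$ therefore lies in $\cP^J$.

The image of $|\wt S|$ in $|S|$ is pro-constructible and contains $\Sigma$. So every point in the closure of $\Sigma$ is a specialization of a point in this image. Specializations stay in one fiber over $\ov\bN$, which finishes the proof.
\end{proof}

\subsection{}\label{ss:sht}
The groups $\mathsf K^n_{L_i}$ form a compact open group subspace $\mathsf K$ of the family of groups $M(L_i)$. Let $\Sht^J\to\Div^J$ be the quotient by $\mathsf K$ of the sheaf of sections $g\in M(X_{S,L}-D)$ that are meromorphic along $D$.

Consider the map $\Sht^J\to\Gr^J$ sending $g$ to its coset. It is the pullback of $B\mathsf K\to\Bun_M$, so it is separated \'etale \cite[4.12, 6.13]{LH24}.

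Define $\cQ^J_i$ in the same way, using $(G_i,K^n)$ for finite $i$ and $(H,K'^n)$ for $i=\infty$. Then $\cQ^J_i\to\Sht^J\times_{\Gr^J}\cP^J_i$ is an injection of \'etale spaces over $\cP_i^J$, so it is an open embedding. Write $\cQ^J$ for the union of the $\cQ_i^J$.

\begin{prop*}
The subspace $\cQ^J\subseteq\Sht^J\times_{\Gr^J}\cP^J$ is open. Consequently, $\cQ^J\to\cP^J$ is separated \'etale.
\end{prop*}
\begin{proof}
Openness can be checked after a v-cover. So let $S$ be strictly totally disconnected, let $g\in M(X_{S,L}-D)$ have coset in $\cP^J(S)$, and let $y:S^\sharp\to X_{S,E}$ be an untilt that avoids the image of $D$. Let $z\in S$ be a point over $\infty$ that maps to $\cQ^J_\infty$. It suffices to show that all points near $z$ with finite index $i$ map to $\cQ^J_i$.

After multiplying $g$ by a section of $\mathsf K$, we can assume that $g$ lies in the image of $\iota$ at $z$. By Lemma \ref{ss:limitfiber}, the value $g(y)\in(\Res_{L/E}M)(S^\sharp)$ then lies in $\cG$ at $z$. Since $\cG$ is smooth and the local ring of $S^\sharp$ at $z$ is henselian, after shrinking $S$ we can write
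\[g(y)=g_0u,\qquad g_0\in\cG(S^\sharp),\qquad u(z)=1.\]
Shrink $S$ further so that $u$ is integral and trivial modulo the $n$-th power of the uniformizer of $E$.

Now consider a geometric point of $S$ with finite index $i$. There, the coset of $g$ is $\vt$-fixed, so $c=g^{-1}\vt(g)$ has no poles. Global functions on the curve are constant, so $c$ lies in $M(L_i)$. Evaluating at $y$ gives $c=u^{-1}\vt(u)$. By Lemma \ref{ss:cocycle}, we have $c=s^{-1}\vt(s)$ for some $s$ in $\mathsf K^n_{L_i}$. Thus $gs^{-1}$ is $\vt$-fixed, and our point maps to $\cQ_i^J$.
\end{proof}

\section{Limits of Satake sheaves}\label{s:satake}
In this section, we extend the Satake sheaves of the $G_i$ over $\infty$. We prove that passing to the limit is restriction from $\wh G$ to $\wh H$.

\subsection{}\label{ss:nearby}
Let $\fo$ be the ring of integers of a finite extension of $\bQ_\ell(\sqrt q)$, and let $\La=\fo/\ell^m$. Write $\jmath$ for the open embedding $\bN\to\ov\bN$ and its base changes. The stalk of $\jmath_*\La$ at $\infty$ is
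\[\La'=\textstyle\big(\prod_\bN\La\big)\big/\big(\bigoplus_\bN\La\big),\]
placed in degree $0$. We view sheaves over $\bN$ as modules over $\prod_\bN\La$, and we take tensor products over this ring. Since $\Div^J\to\ov\bN$ is cohomologically smooth, smooth base change \cite[Proposition 23.16]{Sch17} gives
\begin{equation}\label{eq:base}\tag{$*$}
(\jmath_*\jmath^*\mathbb L)_\infty=\mathbb L_\infty\otimes_\La\La'
\end{equation}
for every local system $\mathbb L$ of finite free $\La$-modules on $\Div^J$.

Let $V$ be in $\Rep\wh G^J_\La$. For finite $i$, geometric Satake \cite[Chapter VI]{FS21} gives a sheaf $\cS_{V,i}$ on $\cP^J_i$. Its total cohomology $\mathsf F(\cS_{V,i})$ over $\Div_i^J$ is $V$, with each weight space twisted by the unramified character given by half its cohomological multidegree. We suppress these twists from the notation. They are independent of $i$ and extend to $\Div^J$.

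The $\cS_{V,i}$ are supported in one bounded part of $\Gr^J$. Define
\[\cA_V=\jmath_*\big((\cS_{V,i})_{i\in\bN}\big),\qquad\Psi(V)=\cA_V|_\infty.\]
By Proposition \ref{ss:closed}, $\cA_V$ is supported on $\cP^J$. So $\Psi(V)$ is a complex of $\La'$-modules on $\Gr^J_H$ with bounded support.

\subsection{}\label{ss:perverse}
Write $\Sat^J_H(\La')$ for the Satake category of $H$.

\begin{prop*}
The complex $\Psi(V)$ lies in $\Sat_H^J(\La')$. There is a natural isomorphism $\mathsf F(\Psi(V))\cong V\otimes_\La\La'$ that respects the gradings by total weight in $X_*(T)_\theta$.
\end{prop*}
\begin{proof}
The $\cS_{V,i}$ descend to the quotient by a jet group $L^m\cG$. By smooth base change, $\cA_V$ is the pullback of the corresponding pushforward on this quotient. Hence $\Psi(V)$ descends to the local Hecke stack of $H$.

Let $\lambda$ be a regular dominant cocharacter of $H$. Then $\Nm\lambda$ is regular dominant for $M$. The associated $\bG_m$-action on $\Gr^J$ factors through $L^+\cG$, so $\cA_V$ is monodromic. On Schubert varieties, this action satisfies the hypotheses for hyperbolic localization \cite[7.11, 7.12]{LH24}. For $\nu$ in $X_*(T)$, let $\CT_\nu$ be the part of total weight $\nu$ of hyperbolic localization, pushed forward to $\Div^J$.

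Hyperbolic localization commutes with pullback and $*$-pushforward along any map of bases \cite[Proposition IV.6.12]{FS21}. Therefore
\[\CT_\nu(\Psi(V))=\big(\jmath_*(\CT_\nu\cS_{V,i})_{i\in\bN}\big)_\infty.\]
The complex $\CT_\nu\cS_{V,i}$ is the sum of the total weight spaces $V_\mu$ with $\Nm\mu=\nu$, placed in degree $\langle2\rho,\mu\rangle=\langle2\rho,\nu\rangle/p$. On $\Gr^J_H$, the functor $\CT_{\Nm\ov\mu}$ is the weight functor of $H$ for $\ov\mu\in X_*(T)_\theta$. By \eqref{eq:base}, this weight functor takes $\Psi(V)$ to the local system
\[\textstyle\bigoplus_{\mu\mapsto\ov\mu}V_\mu\otimes_\La\La',\qquad\text{placed in degree }\langle2\rho,\ov\mu\rangle.\]
A bounded complex on the local Hecke stack lies in the Satake category exactly when its weight functors are finite projective local systems in these degrees \cite[Propositions VI.6.4 and VI.7.7]{FS21}. This proves the first statement.

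Proper pushforward to $\Div^J$ commutes with $\jmath_*$ and with restriction to $\infty$. So \eqref{eq:base} also gives $\mathsf F(\Psi(V))\cong V\otimes_\La\La'$. On every fiber, the grading by $X_*(T)_\theta$ arises from the filtration of $\cA_V$ by the semi-infinite orbits of $M$. The graded pieces of this filtration have cohomology $\CT_\nu\cA_V$, so our isomorphism respects the gradings.
\end{proof}

\subsection{}\label{ss:fusion}
By geometric Satake for $H$, Proposition \ref{ss:perverse} endows $V\otimes_\La\La'$ with an action of $\wh H^J$ that is natural in $V$. Write $\Delta$ for the diagonal of $\Div^J$ or of $\wh G^J$.

\begin{lem*}\hfill
\begin{enumerate}
\item[i)] The base change map $\Delta^*\cA_V\to\cA_{V|\Delta}$ is an isomorphism, and it induces the identity on $V\otimes_\La\La'$.
\item[ii)] If $V=\boxtimes_jV_j$, then $\wh H^J$ acts on $V\otimes_\La\La'$ by the exterior product of the actions of $\wh H$ on the $V_j\otimes_\La\La'$.
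\end{enumerate}
\end{lem*}
\begin{proof}
The map in i) is an isomorphism over $\bN$, by fusion for $G_i$. Over $\infty$, it is a morphism in the Satake category. On total cohomology, it induces the base change map for $\jmath_*$ along $\Div\to\Div^J$, which is the identity under \eqref{eq:base}. Since $\mathsf F$ is conservative, i) follows.

For ii), restrict to the open subspace of $\Div^J$ where the divisors $\sum_k\sigma^kx_j$ are pairwise disjoint. There, $\Gr^J$ is a product of Grassmannians with one leg, and adjunction gives a map $\boxtimes_j\cA_{V_j}\to\cA_V$. Over $\infty$, this is a map $\boxtimes_j\Psi(V_j)\to\Psi(V)$ away from the partial diagonals, and it induces the identity on total cohomology. Restriction to this locus is fully faithful on $\Sat^J_H(\La')$ \cite[Proposition VI.9.3]{FS21}. So the map identifies $\Psi(V)$ with the fusion product of the $\Psi(V_j)$.
\end{proof}

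\subsection{}\label{ss:eta}
If $V$ extends to $(\wh G\rtimes\Ga)^J$, then $\cS_{V,i}$ descends to $\Gr^J_{G_i}$, so $\cA_V$ is $\Ga^J$-equivariant. Since $\Ga^J$ acts trivially on $\Gr_\infty^J$, it acts on $\Psi(V)$ by automorphisms.

\begin{thm*}
There is a homomorphism $\eta:\wh H_{\La'}\to\wh G_{\La'}$ with the following properties.
\begin{enumerate}
\item[i)] For all $J$ and $V$, the isomorphism of Proposition \ref{ss:perverse} identifies $\Psi(V)$ with the Satake sheaf of $V\circ\eta^J$, with trivial action of $W_F^J$.
\item[ii)] If $V$ extends to $(\wh G\rtimes\Ga)^J$, then $\Ga^J$ acts on $\Psi(V)$ through its action on $V$.
\item[iii)] The map $\eta$ is conjugation by a point of $\wh H_{\mathrm{ad}}(\La')$, followed by the inclusion $\wh H\subseteq\wh G$.
\end{enumerate}
\end{thm*}
\begin{proof}
For one leg, Lemma \ref{ss:fusion} shows that the action of $\wh H$ on $V\otimes_\La\La'$ is compatible with tensor products. Tannakian reconstruction therefore gives $\eta$.

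By Lemma \ref{ss:fusion}.ii), $\wh H^J$ acts through $\eta^J$ on exterior products. The coaction embeds any $V$, as a $\La$-module direct summand, into a sum of exterior products, so the same holds for all $V$. We have $\langle2\rho,\mu\rangle=\langle2\rho,\ov\mu\rangle$, so the unramified twists in \ref{ss:nearby} for $G_i$ and for $H$ agree. This proves i).

Part ii) can be checked on total cohomology. There it holds over $\bN$, and hence over $\infty$ by \eqref{eq:base}.

By ii), the action of $\theta$ on a faithful representation of $\wh G\rtimes\Ga$ is an automorphism in the Satake category of $H$. So it commutes with $\eta(\wh H)$, and $\eta$ is an endomorphism of $\wh H=\wh G^\theta$. By the statement on gradings in Proposition \ref{ss:perverse}, $\eta$ is the identity on the maximal torus $\wh T^\theta$. On each geometric fiber, $\eta$ is thus an isogeny that induces the identity on the root datum, so it is an isomorphism. Therefore $\eta$ is an automorphism that fixes the maximal torus pointwise. Such an automorphism is conjugation by a point of the adjoint torus \cite[Theorem 6.1.17]{Con14}.
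\end{proof}

\section{Local Langlands for close groups}\label{s:final}
In this section, we prove Theorems A and B. By arguing by contradiction and passing to a subsequence, it suffices to prove them for large $i$ in any sequence as in \ref{ss:sequence}. We identify all the Hecke algebras of level $n$ using Proposition \ref{ss:heckeiso}.

\subsection{}\label{ss:excursion}
Let $V$ be in $\Rep(\wh G\rtimes\Ga)^J_\fo$, and let $x\in V$ and $\xi\in V^\vee$ be fixed by $\Delta(\wh G)$. Put $f(g_\bullet)=\langle\xi,g_\bullet x\rangle$. For $w_\bullet$ in $W_{E_i}^J$, \cite[Sections VIII.4 and IX.5]{FS21} gives a central element
\[z_{G_i}(f,w_\bullet)\in\cH(G_i(E_i),K^n)_\fo.\]
It depends only on $f$ and $w_\bullet$. It acts on an irreducible representation with parameter $\rho$ by the scalar $f(\rho(w_\bullet))$. For $k=(k_j)$ in $\{0,\dotsc,p-1\}^J$, define a function on $\wh H^J$ by $f_k(h_\bullet)=f((h_j\theta^{k_j})_j)$.

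\begin{thm*}
Let $(\gamma_j)_{j\in J}$ be convergent sequences as in \ref{ss:weil}, and let $m\geq1$. For large $i$, we have
\[z_{G_i}\big(f,(\gamma_{j,i}\wt\sigma_i^{k_j})_j\big)\equiv z_H\big(f_k,(\gamma_{j,\infty})_j\big)\pmod{\ell^m}.\]
\end{thm*}
\begin{proof}
Let $\La=\fo/\ell^m$. By Proposition \ref{ss:sht}, we can pull $\cA_V$ back to $\cQ^J$ and take its $!$-pushforward $\cM_V$ to $\Div^J$. This complex is $\Ga^J$-equivariant.

For finite $i$, base change identifies the fiber of $\cM_V$ with the stalk at the trivial bundle of the Hecke operator $T_V$, applied to the extension by zero of $\cInd_{K^n}^{G_i(E_i)}\La$. By Theorem \ref{ss:eta}.i), the fiber at $\infty$ has the same description for $H$, $V\circ\eta^J$, and $\cInd_{K'^n}^{H(F)}\La'$.

Pull $\cM_V$ back to $Y=(\Spd C)^J$. On each fiber over $\ov\bN$, the result is constant, because Hecke operators take values in Weil-equivariant objects \cite[Corollary IX.2.3]{FS21}. Pullback from $\ov\bN$ to $Y$ is fully faithful \cite[Theorem 19.5]{Sch17}. So the excision triangle for $\bN\subseteq\ov\bN$ shows that $\cM_V|_Y$ comes from a complex $\mathsf M_V$ on $\ov\bN$.

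By Lemma \ref{ss:weil}, $w_\bullet=(\gamma_j\wt\sigma^{k_j})_j$ is an automorphism of $Y$ lying over the automorphism $k$ of $\Div^J$. By full faithfulness, it acts on $\mathsf M_V$. Using Lemma \ref{ss:fusion}.i), we get a composition of morphisms on $\ov\bN$
\[z:\mathsf M_{\mathbf 1}\xrightarrow{\ x\ }\mathsf M_V\xrightarrow{\ w_\bullet\ }\mathsf M_V\xrightarrow{\ \xi\ }\mathsf M_{\mathbf 1}.\]
Its stalk at finite $i$ is the left side of the desired congruence. By Theorem \ref{ss:eta}.ii), its stalk at $\infty$ is the excursion operator of $H$ for the tuple $(\gamma_{j,\infty})_j$ and the function $h_\bullet\mapsto f((\eta(h_j)\theta^{k_j})_j)$. This function equals $f_k$ by Theorem \ref{ss:eta}.iii), since $f_k$ is invariant under simultaneous conjugation.

The sheaf $\cA_{\mathbf 1}$ is supported on the unit section. Above this section, $\cQ$ is given by the \'etale space over $\ov\bN$ with fibers $G_i(E_i)/K^n$ and $H(F)/K'^n$. So $\mathsf M_{\mathbf 1}$ is the sheaf of compactly supported $\jmath_*\La$-valued functions on this space. Let $\delta$ be the indicator function of the identity coset, and write
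\[z(\delta)_\infty=\textstyle\sum_hc_h\mathbf 1_{hK'^n},\]
which is a finite sum with $c_h\in\La$.

Write each $h$ as $g\nu g'$, with $g,g'$ in the Iwahori subgroup and $\nu$ in the normalizer of the torus. Express these three factors using root elements, torus elements, and the $n_a$, and lift the parameters to the rings $L$ and $E$. This gives $h_i\in G_i(E_i)$ converging to $\iota(h)$. By Proposition \ref{ss:heckeiso}, the double cosets of $h_i$ and $h$ correspond for large $i$.

The sections $z(\delta)$ and $\sum_hc_h\mathbf 1_{h_iK^n}$ have the same stalk at $\infty$, so they agree for large $i$. Each $z(\delta)_i$ is bi-invariant, and corresponding double cosets contain the same number of cosets. Hence $z(\delta)_i$ corresponds to $z(\delta)_\infty$, as desired.
\end{proof}

\subsection{}\label{ss:depth}
Let $P$ be an open subgroup of the wild inertia subgroup of $W_F$ that is normal in $W_F$. It contains some $I^d_F$, so for large $i$ it corresponds to a subgroup $P_i\subseteq W_{L_i}$.

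\begin{lem*}
We can choose $P$ so that the parameters of all representations of level $n$ over $\ov\bF_\ell$ or $\ov\bQ_\ell$ are trivial on $P$ for $H$, and trivial on $P_i$ for $G_i$ with $i$ large.
\end{lem*}
\begin{proof}
For $H$, this is \cite[Proposition IX.5.1]{FS21}. Suppose that no $P$ works for the $G_i$. A diagonal argument gives a convergent sequence $\gamma$ in wild inertia with $\gamma_\infty=1$, and infinitely many $i$ for which some parameter $\rho_i$ of a representation of level $n$ has $\rho_i(\gamma_i)\neq1$. Over $\ov\bQ_\ell$, the restriction to wild inertia is constant on Bernstein components, so we can take these representations to be $\ell$-integral.

Apply Theorem \ref{ss:excursion} to the pair $(\gamma,1)$ and to the coefficients of the characteristic polynomial of $g_1g_2^{-1}$ in a faithful representation. For large $i$, all eigenvalues of $\rho_i(\gamma_i)$ reduce to $1$. As $\rho_i(\gamma_i)$ has $p$-power order, it is trivial, which is a contradiction.
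\end{proof}

\subsection{}\label{ss:proofA}
Fix such a $P$, and put $\mathsf W=W_F/P\times\Ga$. For large $i$, the map $\kappa$ and restriction to $L_i$ induce an isomorphism $W_{E_i}/P_i\cong\mathsf W$. For a convergent sequence $\gamma$ and large $i$, it sends $\gamma_i\wt\sigma_i^k$ to $(\gamma_\infty,k)$.

Write $Z$ for the scheme of $L$-parameters $\mathsf W\to\wh G\rtimes\Ga$, which is affine of finite type over $\bZ_\ell$ \cite[Theorem VIII.1.3]{FS21}. For $\pi'$ of level $n$ with corresponding representation $\pi_i$ of $G_i(E_i)$, we get semisimple points
\[\rho_i=\LLC_{G_i}(\pi_i),\qquad\rho_\infty=\LLC_H(\pi')^G\]
of $Z$. The \emph{excursion functions} $\rho\mapsto f(\rho(w_\bullet))$, for $w_\bullet$ in $\mathsf W^J$, separate conjugacy classes of semisimple parameters. They generate $\cO(Z)^{\wh G}$ after inverting $\ell$ \cite[Section VIII.3]{FS21}.

\begin{proof}[Proof of Theorem A]
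Since $Z\times Z$ is noetherian, finitely many excursion functions suffice to separate semisimple parameters. Theorem \ref{ss:excursion} with $m=1$ shows that, for large $i$, these functions agree on $\rho_i$ and $\rho_\infty$ for every $\pi'$ of level $n$ over $\ov\bF_\ell$.
\end{proof}

\subsection{}
We turn to $\ov\bQ_\ell$-coefficients.

\begin{proof}[Proof of Theorem B.i) and B.ii)]
Enlarge $\fo$ so that the connected components of $Z_{\ov\bQ_\ell}$ are defined over $\fo[1/\ell]$. Let $e$ be the idempotent of one of them. It is a polynomial over $\fo[1/\ell]$ in finitely many excursion functions. It induces central idempotents $e_i$ and $e_\infty$ of the Hecke algebra, which act on $\pi'$ by $e(\rho_i)$ and $e(\rho_\infty)$.

By Theorem \ref{ss:excursion}, $\epsilon=e_i-e_\infty$ has coefficients in $\ell\fo$ for large $i$. Since $\epsilon^3=\epsilon$, we get $\epsilon=0$. So for large $i$, the parameters $\rho_i$ and $\rho_\infty$ lie in the same component for every $\pi'$ of level $n$.

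Semisimple parameters have finite image on inertia. Hence excursion functions of tuples in inertia take countably many values, so they are constant on components. This proves i).

The image of $\rho_\infty$ contains $\theta$, so its centralizer in $\wh G$ equals the centralizer of $\rho'$ in $\wh H$. If this is finite, then $\rho_\infty$ is elliptic and $Z(\wh G)^\theta$ is finite. The orbit of $\rho_\infty$ is then a connected component \cite[Section X.2]{FS21}, which proves ii).
\end{proof}

\subsection{}\label{ss:heights}
For Theorem B.iii), we need a bound on Frobenius eigenvalues that does not depend on the wild extension. Fix a faithful representation $V$ of $\wh G\rtimes\Ga$ defined over $\bZ$.

\begin{lem*}
There is a constant $c$ with the following property. Let $L/E$ be a wild extension of characteristic $p$, let $\pi$ be a supercuspidal representation of $G(E)$ with central character of finite order, and let $w\in W_E$ have degree $r>0$. Then for each eigenvalue $\beta$ of $\LLC_G(\pi)(w)$ on $V$, the number $q^{cr}\beta$ is an algebraic integer whose conjugates have absolute value at most $q^{2cr}$.
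\end{lem*}
\begin{proof}
Realize $L/E$ as the completion, at a place $v$, of a cyclic extension of global function fields. Using Poincar\'e series as in \cite{GLo18}, realize $\pi$ as a component of a cuspidal automorphic representation with central character of finite order. By \cite{Laf18,GL17,LH23}, there is a lisse sheaf on an open curve whose Frobenius eigenvalues are those of the Satake parameters on $V$, and whose semisimplified local representation at $v$ is $V\circ\LLC_G(\pi)$.

Integral Hecke operators preserve the lattice of $\bZ$-valued cusp forms, and all Galois conjugates of our automorphic representation are unitary. The Satake isomorphism then gives the asserted bounds at every unramified place $u$, with $r=\deg u$ and a constant depending only on $V$.

Each irreducible constituent of the sheaf is pure for every isomorphism $\ov\bQ_\ell\cong\mathbb C$ \cite[Corollaire VII.8]{Laf02}. By \cite[1.8.4]{Del80}, its weights at $v$ differ from its generic weight by less than its rank. By \cite[1.10.3]{Del80}, bounds on nonarchimedean absolute values of Frobenius eigenvalues also extend to $v$. This gives the result after enlarging the constant in terms of $\dim V$.
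\end{proof}

\begin{proof}[Proof of Theorem B.iii)]
Conditions a) and b) pass to $\theta$-stable standard Levi subgroups. The bijection $\pi\leftrightarrow\pi'$ respects supercuspidal support and unramified twists by Proposition \ref{ss:support}, and so does $\LLC$ by \cite[Theorem I.9.6]{FS21}. Up to unramified twist, each Levi subgroup has finitely many supercuspidal representations of level $n$. So it suffices to treat one supercuspidal $\pi'$ with central character of finite order.

The $\pi_i$ are then supercuspidal. The split center of $G_i$ acts on them through elements that correspond to central elements of $H(F)$, so their central characters also have finite order.

Let $w\in\mathsf W$ have positive degree. By Scholze \cite[Theorem 1.2]{Sch25}, the excursion operator for $\rho\mapsto\tr(\rho(w)\mid V)$ is defined over $\bQ(\sqrt p)$. Since $\pi'$ is defined over a number field, the traces $\tr(\rho_i(w)\mid V)$ lie in a number field independent of $i$. By the lemma, they take finitely many values. By Theorem \ref{ss:excursion}, they converge $\ell$-adically to $\tr(\rho_\infty(w)\mid V)$, so they equal it for large $i$.

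Consider the closed subset of $Z_{\ov\bQ_\ell}/\!\!/\wh G$ defined by these equalities of traces, for all $w$ of positive degree. The equalities determine the semisimple representation $V\circ\rho$, so this subset is finite \cite[Theorem 1.1]{Mar03}. By noetherianity, finitely many $w$ define it, so it contains $\rho_i$ for large $i$. Every excursion function of $\rho_i$ converges to its value at $\rho_\infty$. Hence $\rho_i=\rho_\infty$ for large $i$.
\end{proof}

\appendix
\section{Hecke algebras of close groups}\label{s:hecke}
In this appendix, we construct the isomorphism of Hecke algebras used above. We follow Howe's method \cite{How85}, which Ganapathy \cite{Gan15} extended to split groups. Let $L/E$ be a wild extension with break $b>n$.

\subsection{}\label{ss:data}
For each orbit $a$ of roots, choose $\alpha\in a$, compatibly with negation. If $|a|=p$, put $E_a=L$ and $x_a(u)=\prod_kx_{\theta^k\alpha}(\sigma^ku)$. If $|a|=1$, put $E_a=E$ and $x_a=x_\alpha$. Write $\fp_a\subseteq\cO_a$ for the maximal ideal and integers of $E_a$.

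The $x_a(\fp_a^k)$ are the affine root groups of $G(E)$, and they are indexed by the affine roots of $H(F)$ \cite[\S4.2]{BT84}. Let $N$ be the normalizer in $G(E)$ of the maximal torus, and let $T_0$ be the maximal compact subgroup of this torus. Let $\Iw$ be the Iwahori subgroup of elements of $G(E)\cap M(\cO_L)$ that lie in $B$ mod $\varpi$. Put $T_n=T_0\cap K^n$ and $m_a=n|a|/p$. Then $K^n$ is normal in $\Iw$, and
\[K^n=\prod_{a<0}x_a(\fp_a^{m_a+1})\cdot T_n\cdot\prod_{a>0}x_a(\fp_a^{m_a}).\]
The same formula, with $y_a$ and the same exponents, describes $K'^n$. We use primes for the corresponding subgroups of $H(F)$.

We have identifications
\[\cO_L/\varpi^{n+1}\cong\cO_F/t^{n+1},\qquad L^\times/(1+\varpi^n\cO_L)\cong F^\times/(1+t^n\cO_F).\]
Since $b>n$, the automorphism $\sigma$ acts trivially on the left sides, and the images of $\cO_E$ and $E^\times$ are the $p$-th powers. Taking $p$-th roots when $|a|=1$, we get
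\begin{equation}\label{eq:rings}\tag{$\dagger$}
\cO_a/\fp_a^{m_a+1}\cong\cO_F/t^{m_a+1},\qquad E_a^\times/(1+\fp_a^{m_a})\cong F^\times/(1+t^{m_a}\cO_F).
\end{equation}

By comparing generators using \ref{ss:iota}, we see that $\Iw$ and $\iota(\Iw')$ have the same image in $M(\cO_F/t^{n+1})$. Likewise, $N$ and $\iota(N')$ have the same image in $N_M(T)(F)/T(1+t^n\cO_F)$. This gives isomorphisms
\begin{equation}\label{eq:groups}\tag{$\ddagger$}
\Iw/K^n\cong\Iw'/K'^n,\qquad N/T_n\cong N'/T'_n.
\end{equation}
They agree on $T_0/T_n$, they match $x_a$ with $y_a$ via \eqref{eq:rings}, and they preserve the length function $l$ of the extended affine Weyl group $N/T_0$.

\subsection{}\label{ss:heckeiso}
Write $[g]$ for the indicator function of the double coset of $g$. Extend $l$ to the group using the Iwahori--Bruhat decomposition.

\begin{prop*}
There is a ring isomorphism $\cH(G(E),K^n)_\bZ\cong\cH(H(F),K'^n)_\bZ$ that matches the elements $[g\nu g']$, for $g,g'\in\Iw$ and $\nu\in N$, via \eqref{eq:groups}. It preserves the volumes of double cosets.
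\end{prop*}
\begin{proof}
The following discussion applies to either group. The product formula for $K^n$ shows that $K^ngK^n$ consists of $q^{l(g)}$ cosets. Comparing volumes, we get $[g][g']=[gg']$ whenever lengths add. In particular:
\begin{enumerate}
\item[R1:] $[g][g']=[gg']$ for $g,g'\in\Iw$;
\item[R2:] $[\nu][\nu']=[\nu\nu']$ for $\nu,\nu'\in N$ with $l(\nu\nu')=l(\nu)+l(\nu')$;
\item[R3:] $[\nu][g]=[\nu g\nu^{-1}][\nu]$ for $\nu\in N$ and $g\in\Iw\cap\,\nu^{-1}\Iw\nu$.
\end{enumerate}

Let $s$ be a simple affine reflection whose root has gradient $a$. It comes with a homomorphism from $\mathrm{SL}_2(E_a)$. Write $x_s(u)$, $x_{-s}(u)$, and $\nu_s(u)$ for the images of
\[\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\u&1\end{pmatrix},\qquad\begin{pmatrix}0&u\\-u^{-1}&0\end{pmatrix}.\]
We normalize these, using $\varpi$ or its norm (and $t$ for $H$), so that $x_s(\cO_a)$ is the affine root group of $s$. Put $\nu_s=\nu_s(1)$. Since $K^n=(K^n\cap\nu_s^{-1}K^n\nu_s)\,x_s(\fp_a^{m_a})$, we have for $u$ in $\cO_a$:
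\begin{enumerate}
\item[R4:] $[\nu_s][x_s(u)][\nu_s]=\sum_vq^{1-l(g_v)}[g_v]$, where $g_v=\nu_sx_s(v)\nu_s$ and $v$ runs over $(u+\fp_a^{m_a})/\fp_a^{m_a+1}$.
\end{enumerate}
Here $g_v=\nu_s^2x_{-s}(-v)$ lies in $\Iw$ if $v\in\fp_a$, and otherwise
\[[g_v]=[x_s(-v^{-1})][\nu_s(-v^{-1})][x_s(-v^{-1})].\]

Let $\mathsf A$ be the ring generated by symbols for $\Iw/K^n$ and $N/T_n$, identified on $T_0/T_n$, subject to $[1]=1$ and R1--R4. We claim that the products $[g][\nu][g']$ span $\mathsf A$. Their span is stable under left multiplication by generators of length zero, so it suffices to treat $[\nu_s]$. By R3, we can assume that $g=x_s(u)$. If $l(\nu_s\nu)>l(\nu)$, then R3 moves $g$ past $\nu$, and R2 applies. Otherwise R2 gives $[\nu]=[\nu_s][\nu']$, and R4 reduces us to the previous case. This proves the claim.

Next, $[g][\nu][g']\in\mathsf A$ depends only on the double coset of $g\nu g'$. Indeed, given two expressions for one double coset, we can use $T_0$ and $K^n$ to arrange that $g\nu g'=g_1\nu g_1'$. Then $g_1'g'^{-1}$ lies in $\Iw\cap\,\nu^{-1}\Iw\nu$, and R3 applies. Hence the natural surjection from $\mathsf A$ to the Hecke algebra is an isomorphism.

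It remains to see that \eqref{eq:groups} matches the relations. This is clear for R1 and R2, and it follows from \eqref{eq:rings} for R4. It suffices to impose R3 for $g$ in $T_0$, where it follows from R2, and for root elements. Conjugation by $\nu$ multiplies the parameter of a root element by a sign and the value of a root, and it may apply a power of $\sigma$. So it is compatible with the second isomorphism in \eqref{eq:rings}, which determines classes in $\Iw/K^n$.
\end{proof}

\subsection{}\label{ss:support}
We conclude by recording a compatibility over $\ov\bQ_\ell$.

\begin{prop*}
The bijection $\pi\leftrightarrow\pi'$ respects unramified twists and supercuspidal support.
\end{prop*}
\begin{proof}
On both groups, unramified characters factor through the Kottwitz map to $\pi_1(M)_\theta=\pi_1(H)$. The value of this map on $g\nu g'$ depends only on the image of $\nu$ in $N/T_0$, which proves the first statement.

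Let $G_0U$ be a standard parabolic subgroup, and put $K_0^n=K^n\cap G_0(E)$. Let $z$ be a strictly positive central element of $G_0(E)$. By \cite[Theorem 7.9]{BK98}, $(\pi_U)^{K^n_0}$ is the localization of $\pi^{K^n}$ at $[z]$, and the double coset of a positive element $g$ of $G_0(E)$ acts on it through $[g]$, rescaled by the modulus character. Positivity and the modulus character depend only on the image of $g$ in $N/T_0$. The isomorphisms \eqref{eq:groups} for $G_0$ are restrictions of those for $G$. Hence these modules correspond for $\pi$ and $\pi'$.

If $\pi$ embeds in the parabolic induction of an irreducible $\tau$, then $\tau$ has level $n$. This follows from $G(E)=G_0(E)U(E)N\Iw$, since each $\nu K^n\nu^{-1}\cap G_0(E)$ is conjugate in $G_0(E)$ to $K^n_0$. So $\pi$ is supercuspidal exactly when $(\pi_U)^{K_0^n}=0$ for all proper standard parabolic subgroups. In general, its supercuspidal support is given by any simple subquotient of the normalized $(\pi_U)^{K^n_0}$, for $G_0$ minimal such that this module is nonzero. The same holds for $\pi'$, so the result follows.
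\end{proof}

\end{document}
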